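\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathfrak{c}}

\title{Sharp volume and band width estimates via the trace norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N$ be a closed non-flat Einstein manifold, either of non-positive sectional curvature and dimension at most five, or of negative sectional curvature and dimension six.
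We prove that a closed Riemannian manifold which maps to $N$ with degree $d$ and has scalar curvature at least that of $N$ has volume at least $|d|\vol(N)$.
Thus the Einstein metric realises the Yamabe invariant of $N$.
This covers the compact quotients of $\mathrm{SL}_3(\R)/\mathrm{SO}(3)$ and of complex hyperbolic $3$-space.
We also obtain a band width estimate which allows negative lower bounds on the scalar curvature.
Both results follow from a sharp pointwise bound on the Jacobian of maps which minimise a regularised trace norm of the differential.
\end{abstract}

\section{Introduction}

A positive lower bound on the scalar curvature limits the size of a manifold whose topology is rich enough.
Gromov \cite{GroMI} made this precise for torical bands, and Zeidler \cite{Zei} proved that $M\times[-1,1]$ has width at most $C/\sqrt\sigma$ whenever $\scal\ge\sigma>0$ and $M$ is a closed spin manifold with non-zero Rosenberg index.
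This includes every closed spin manifold of non-positive sectional curvature.
But the estimate treats a negatively curved $M$ just like a flat torus, and it is void for $\sigma\le0$.
For such manifolds the basic quantitative question is how negative the scalar curvature has to be.
The expected answer is the following.

\begin{conj}\label{Conj}
Let $N$ be a closed connected oriented Einstein manifold with $\sec_N\le0$ and $\scal_N<0$.
If a closed oriented Riemannian manifold $X$ satisfies $\scal_X\ge\scal_N$ and admits a map $X\to N$ of degree $d$, then $\vol(X)\ge|d|\vol(N)$.
\end{conj}

For real hyperbolic $N$ this is Schoen's conjecture \cite{Sch}, whose three-dimensional case follows from Perelman's work, see \cite{And}.
Our concern is the case of variable curvature, in particular that of locally symmetric spaces of higher rank.
There it is a strong form of the minimal volume problem.
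Besson, Courtois and Gallot \cite{BCG} proved the inequality for real hyperbolic $N$ under a lower bound on the \emph{Ricci} curvature.
Connell and Farb \cite{CF} extended their method to most spaces of higher rank, with non-sharp constants.
LeBrun \cite{LeB} used Seiberg--Witten theory to prove the sharp inequality for metrics on a K\"ahler--Einstein surface $X=N$; this argument depends on the smooth structure of $X$.
Recently, the bound $\int_X(\scal^-)^{n/2}\ge a_n\|X\|$ in terms of simplicial volume was announced in \cite{OAI1}, with a dimensional constant $a_n>0$.
Here $\scal^-=\max(0,-\scal)$.

Call a closed connected Riemannian $n$-manifold $N$ \emph{admissible} if
\[
 3\le n\le5\ \text{ and }\ \sec_N\le0,\qquad\text{or}\qquad n=6\ \text{ and }\ \sec_N<0 .
\]
Our main result proves Conjecture~\ref{Conj} for these manifolds.

\begin{thm}\label{MainTheorem}
Let $N$ be an admissible oriented Einstein $n$-manifold with $\scal_N<0$.
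Let $X$ be a closed connected oriented Riemannian $n$-manifold with a map $X\to N$ of degree $d\neq0$.
Then
\[
 \int_X(\scal_X^-)^{n/2}\ \ge\ |d|\,|\scal_N|^{n/2}\vol(N).
\]
In particular, $\scal_X\ge\scal_N$ implies $\vol(X)\ge|d|\vol(N)$, and equality then forces $X$ to be Einstein.
\end{thm}

Recall that the Yamabe invariant $\mathcal Y(X)$ is the supremum of the Yamabe constants of all conformal classes on $X$.

\begin{cor}\label{CorYamabe}
In the situation of Theorem~\ref{MainTheorem}, we have
\[
 \mathcal Y(N)=\scal_N\cdot\vol(N)^{2/n}\qquad\text{and}\qquad\mathcal Y(X)\le|d|^{2/n}\,\mathcal Y(N).
\]
Moreover, $\mathcal Y(N\#Z)=\mathcal Y(N)$ for every closed connected oriented $n$-manifold $Z$ with $\mathcal Y(Z)\ge0$.
\end{cor}

\begin{ex}
The results apply to the compact oriented quotients of
\[
 \mathrm{SL}_3(\R)/\mathrm{SO}(3),\qquad H^2\times H^3,\qquad H^2\times H^2,\qquad \mathbb{C}H^2,\qquad \mathbb{C}H^3,
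\]
with the products scaled to be Einstein.
To our knowledge, no Yamabe invariant of a quotient of the first, second or last space had been computed.
For the first space, the sharp volume bound appears to be new even under the stronger hypothesis of a lower Ricci curvature bound.
The results also apply to the negatively curved Einstein $4$-manifolds of Fine and Premoselli \cite{FP}, which are not locally symmetric.
\end{ex}

We now return to bands.
A \emph{band} is a compact manifold $V$ whose boundary is divided into two non-empty unions of components $\partial_\pm V$.
A closed hypersurface $\Sigma_0$ in the interior is \emph{separating} if it cuts $V$ into two pieces $V_\pm\supset\partial_\pm V$ with $V_-\cap V_+=\Sigma_0$.

\begin{thm}\label{BandTheorem}
Let $N$ be as in Theorem~\ref{MainTheorem}.
Let $V$ be an oriented Riemannian band of dimension $n+1$ with $\scal_V\ge\sigma$, where $\sigma\in\R$ is arbitrary.
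Let $\Sigma_0$ be a separating hypersurface with $\dist(\Sigma_0,\partial V)\ge l>0$, and suppose that some map $V\to N$ has degree $d\ne0$ on $\Sigma_0$.
Then
\[
 \sigma+|\scal_N|\left(\frac{|d|\vol(N)}{\vol(\Sigma_0)}\right)^{2/n}\le\ \frac{n}{n+1}\cdot\frac{\pi^2}{l^2}.
\]
\end{thm}

Omitting the volume term gives the usual band width inequality with the optimal constant.
The products $N\times[-l,l]$ with $l\to\infty$ show that the coefficient of the volume term is optimal as well.

\begin{rem}
The proof of Theorem~\ref{MainTheorem} deforms the given map until its Jacobian is almost at most one everywhere.
We do this by minimising a regularisation of the integral of the \emph{trace norm} of the differential, that is, of the sum of its singular values.
Where the differential is invertible, the derivative of the trace norm is an isometry between tangent spaces.
For this reason the resulting Bochner formula contains the scalar curvature of $X$ in place of its Ricci curvature.
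\end{rem}

\begin{rem}
For real-valued functions our system is a capillary equation, and our Bochner formula is a form of the Schoen--Yau identity for Jang's equation \cite{SY}.
Scalar equations of this kind are applied one coordinate at a time in \cite{OAI2}.
The logarithm of the volume element of a graph is the classical test function for the minimal surface system, see \cite{Wan}.
Trace norm energies have been studied for maps from surfaces \cite{TV,BMS}.
What is new here is the use of this energy in higher dimensions, its relation to scalar curvature, and the maximum principle in Section~\ref{sec:Technical}.
\end{rem}

\begin{rem}
We do not prove Conjecture~\ref{Conj} for $n\ge7$, nor for $n=6$ if $N$ has planes of zero curvature.
The restriction comes from an algebraic inequality, Lemma~\ref{Algebra}, which is false for $n\ge7$.
\end{rem}

In Section~\ref{sec:Technical}, we prove the Jacobian estimate.
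Section~\ref{sec:Applications} derives the results stated above from it.
Appendix~\ref{AppendixExistence} combines our a priori estimates with standard elliptic theory to solve the system.

\section{The quantitative Jacobian estimate}\label{sec:Technical}

For a closed $n$-manifold $N$ with $\sec_N\le0$, set
\[
 \cN(N)=\inf\sum_{i\ne j}|\sec_N(\varepsilon_i,\varepsilon_j)|\,t_it_j .
\]
The infimum runs over all orthonormal bases $\varepsilon_1,\dots,\varepsilon_n$ of tangent spaces of $N$ and all $t_i>0$ with $t_1\cdots t_n=1$.
If $N$ is Einstein, then $\sum_{j\neq i}|\sec_N(\varepsilon_i,\varepsilon_j)|=|\scal_N|/n$ for each $i$.
So the weighted inequality of arithmetic and geometric means gives
\begin{equation}\label{eq:Einstein}
 \cN(N)=|\scal_N| .
\end{equation}

\begin{thm}\label{TechnicalTheorem}
Let $N$ be admissible with $\cN=\cN(N)>0$.
Let $(X,g)$ be a closed connected Riemannian $n$-manifold with $\scal_g\ge-\sigma$, where $\sigma\ge0$.
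Then for each $J>(\sigma/\cN)^{n/2}$, every map $f\colon X\to N$ is homotopic to a smooth map $u$ with $|\Jac u|\le J$ everywhere.
\end{thm}

We use the following setup.
By the theorem of Eells and Sampson \cite{ES}, we may assume that $f$ is smooth and harmonic.
Let $\ell$ be its Lipschitz constant, and fix a lift $\tilde f\colon\tilde X\to\tilde N$ to the universal coverings.
We consider maps $\tilde u\colon\tilde X\to\tilde N$ which are equivariant for the same homomorphism of fundamental groups as $\tilde f$.
They descend to maps $u\colon X\to N$ homotopic to $f$.
The expressions
\[
 \rho=\dist(\tilde u,\tilde f),\qquad U=-\exp_{\tilde u}^{-1}(\tilde f)
\]
descend to a function on $X$ and to a smooth section of $u^*TN$, with $|U|=\rho$.

For a square matrix $\xi$, let $L(\xi)=\tr(1+\xi^*\xi)^{1/2}$.
This is a smooth function with gradient $\xi(1+\xi^*\xi)^{-1/2}$.
Given $T>0$, we put
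\[
 Y=T\,du\,(1+T^2du^*du)^{-1/2}\in\Omega^1(X;u^*TN),\qquad\tau=\dv Y .
\]
For $m>0$, the Euler--Lagrange equation of $\int_X\bigl(T^{-1}L(T\,du)+\frac m2\rho^2\bigr)$ is
\begin{equation}\label{eq:System}
 \tau=mU .
\end{equation}
The proof of the next statement is given in Appendix~\ref{AppendixExistence}.
It uses Lemmas~\ref{Bochner}--\ref{Maximum} below, which are a priori statements about smooth maps.

\begin{prop}\label{Existence}
If $N$ is admissible, then \eqref{eq:System} has a smooth solution for all $T,m>0$.
\end{prop}

At a given point, choose orthonormal bases $e_i$ of $TX$ and $\varepsilon_i$ of $TN$ such that $T\,du(e_i)=s_i\varepsilon_i$ with $s_1\ge\dots\ge s_n\ge0$.
Write
\[
 w_i=\sqrt{1+s_i^2},\qquad y_i=\frac{s_i}{w_i},\qquad t_i=\frac{s_iy_i}{T}=\frac{w_i-w_i^{-1}}{T}.
\]
Then $Y_i:=Y(e_i)=y_i\varepsilon_i$ and $t_i\ge(w_i-1)/T$.
Let $K^X_{ij}$ and $K^N_{ij}$ be the sectional curvatures of the planes spanned by $e_i,e_j$ and by $\varepsilon_i,\varepsilon_j$.

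The graph of $u$ in $(X\times N,g+T^2g_N)$ has the induced metric $g_u=g+T^2u^*g_N$.
Its volume element relative to $g$ is
\[
 W=w_1\cdots w_n=e^{\varphi},\qquad\text{and}\qquad|\Jac u|\le W/T^n .
\]
Its second fundamental form and mean curvature vector have the orthonormal components
\[
 A_{ij}^k=\frac{T\langle\nabla du(e_i,e_j),\varepsilon_k\rangle}{w_iw_jw_k},\qquad H^k=\sum_iA_{ii}^k .
\]
We start with the Bochner formula for $\varphi$.
It holds in all dimensions.

\begin{lem}\label{Bochner}
Every smooth map $u$ satisfies
\begin{equation}\label{eq:Bochner}
 2\Delta_{g_u}\varphi\ \ge\ \scal_g-\sum_{i\ne j}\frac{K^X_{ij}}{w_i^2w_j^2}+\sum_{i\ne j}|K^N_{ij}|\,t_it_j+2\langle Y,\nabla\tau\rangle+\mathcal Q,
\end{equation}
where
\[
 \mathcal Q=\sum_{i,j}\langle\nabla_iY_j,\nabla_jY_i\rangle+\sum_{i,j,k}s_js_kA_{ij}^kA_{ik}^j+|A|^2+|\tau|^2-|H|^2 .
\]
\end{lem}
\begin{proof}
Unless indicated otherwise, derivatives are taken with respect to $g$.
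Let $\gamma=g_u^{-1}$, and let $C=\nabla^{g_u}-\nabla$ be the difference of the Levi-Civita connections.
Then
\[
 C_{ij}^k=\frac{s_kw_iw_j}{w_k}A_{ij}^k,\qquad \sum_iC_{ij}^i=\nabla_j\varphi,\qquad\nabla_i\gamma^{jk}=-\sum_l\bigl(C_{il}^j\gamma^{lk}+C_{il}^k\gamma^{jl}\bigr).
\]
With the summation convention, put $Z^i=\gamma^{jk}C^i_{jk}$ and $Q=\gamma^{jk}C^i_{jl}C^l_{ik}$.
The first formula shows that $Q$ is the second sum in $\mathcal Q$.
The other two give
\[
 \dv\gamma=-Z-\gamma(d\varphi),\qquad\dv\bigl(\gamma(d\varphi)\bigr)=\Delta_{g_u}\varphi-|d\varphi|_{g_u}^2,\qquad\gamma^{jk}\nabla_iC^i_{jk}=\dv Z+2Q .
\]
Contract the identity
$\Ric^{g_u}_{jk}=\Ric_{jk}+\nabla_iC^i_{jk}-\nabla_jC^i_{ik}+C^i_{il}C^l_{jk}-C^i_{jl}C^l_{ik}$
with $\gamma$.
As $\Delta_{g_u}\varphi=\gamma^{jk}\nabla_j\nabla_k\varphi-Z(\varphi)$, we obtain
\begin{equation}\label{eq:Intrinsic}
\begin{aligned}
 \scal_{g_u}&=\langle\gamma,\Ric\rangle+\dv Z+Q-\Delta_{g_u}\varphi\\
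 &=\langle\gamma,\Ric\rangle-\dv\dv\gamma+Q-2\Delta_{g_u}\varphi+|d\varphi|^2_{g_u}.
\end{aligned}
\end{equation}

Next, $\gamma=g^{-1}-P$ with $P_{ij}=\langle Y_i,Y_j\rangle$, because $w_i^{-2}=1-y_i^2$.
The Ricci identity on $T^*X\otimes u^*TN$ yields
\[
 \dv\dv P=|\tau|^2+2\langle Y,\nabla\tau\rangle+\sum_{i,j}\langle\nabla_iY_j,\nabla_jY_i\rangle+\langle P,\Ric\rangle-\sum_{i\ne j}K^N_{ij}\,t_it_j .
\]
Since $\langle\gamma,\Ric\rangle+\langle P,\Ric\rangle=\scal_g$, only the scalar curvature survives when this is inserted in \eqref{eq:Intrinsic}.
Finally, the Gauss equation for the graph reads
\[
 \scal_{g_u}=\sum_{i\ne j}\Bigl(\frac{K^X_{ij}}{w_i^2w_j^2}+\frac{K^N_{ij}y_i^2y_j^2}{T^2}\Bigr)+|H|^2-|A|^2 .
\]
Solve for $2\Delta_{g_u}\varphi$ and discard the non-negative terms $|d\varphi|^2_{g_u}$ and $-K^N_{ij}y_i^2y_j^2/T^2$.
\end{proof}

The following inequality is the core of the argument.

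\begin{lem}\label{Algebra}
Let $n\le6$. Put $\Lambda=w_2$ if $n=6$ and $w_4\le2$, and $\Lambda=1$ otherwise. Then
\[
 \mathcal Q\ \ge\ \frac{|A|^2}{90\Lambda}-23\Lambda|\tau|^2 .
\]
\end{lem}
\begin{proof}
At $\xi=\operatorname{diag}(s_i)$, the derivative of $(1+\xi^*\xi)^{1/2}$ in the direction $\dot\xi$ has the entries $(s_k\dot\xi^k_j+s_j\dot\xi^j_k)/(w_j+w_k)$.
It follows that
\begin{equation}\label{eq:DY}
\begin{gathered}
 \langle\nabla_iY_j,\varepsilon_k\rangle=w_i\bigl(\alpha_{jk}A_{ij}^k-\beta_{jk}A_{ik}^j\bigr),\\
 \alpha_{jk}=\frac{w_jw_k+1}{w_j+w_k},\qquad\beta_{jk}=\frac{s_js_k}{w_j+w_k}.
\end{gathered}
\end{equation}
Note that $1\le\alpha_{jk}\le\min(w_j,w_k)$, $\alpha_{jk}^2-\beta_{jk}^2=1$ and $\alpha_{jj}-\beta_{jj}=1/w_j$.
The form $\mathcal Q$ splits into one block for each set of three distinct indices, and one block for each index $a$.

First, consider three distinct indices, say $1,2,3$.
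Put $x_k=A_{ij}^k$ for $\{i,j,k\}=\{1,2,3\}$.
In the sums below, $k$ runs over $1,2,3$ and $i<j$ are the other two indices.
The first two terms of $\mathcal Q$ contribute $2q$, where
\[
 q=\sum_k\Bigl(w_iw_j(\alpha_{jk}x_k-\beta_{jk}x_j)(\alpha_{ik}x_k-\beta_{ik}x_i)+s_is_jx_ix_j\Bigr).
\]
Let $\Pi=(w_1+w_2)(w_1+w_3)(w_2+w_3)$ and $\omega=w_1w_2w_3$.
Expanding, and using $s_k^2=w_k^2-1$, we find
\begin{align*}
 \Pi q&=\sum_k\Bigl(w_iw_j(w_i+w_j)(w_iw_k+1)(w_jw_k+1)\,x_k^2-2\omega\,s_is_js_k^2\,x_ix_j\Bigr)\\
 &\ge\omega^2\sum_k\Bigl((w_i+w_j)x_k^2-2w_k|x_ix_j|\Bigr)=\omega^2\sum_kw_k(|x_i|-|x_j|)^2\ge0 .
\end{align*}
These components do not occur in $\tau$ or $H$.
So this block is at least its share of $|A|^2$.

Second, fix an index $a$.
For $i\ne a$, write $\alpha_i=\alpha_{ia}$, $\beta_i=\beta_{ia}$ and
\[
 z=A_{aa}^a,\quad x_i=A_{ii}^a,\quad v_i=A_{ia}^i,\quad k_i=w_i\alpha_i,\quad\xi_i=k_ix_i-w_i\beta_iv_i .
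\]
By \eqref{eq:DY}, the $a$-th components of $\tau$ and $H$ are $\tau^a=z+\sum\xi_i$ and $H^a=z+\sum x_i$.
The block equals $F+(\tau^a)^2-(H^a)^2$, where $F=(1+w_a^2)z^2+\sum_{i\ne a}F_i$ and
\begin{align*}
 F_i&=\xi_i^2+2w_av_i(\alpha_iv_i-\beta_ix_i)+2s_is_ax_iv_i+s_i^2v_i^2+x_i^2+2v_i^2\\
 &=(\xi_i-x_i)^2+2k_ix_i^2+D_iv_i^2,\qquad D_i=2w_a\alpha_i+s_i^2+2 .
\end{align*}
In particular, $F$ is at least the share of this block in $|A|^2$.
We must bound $(H^a)^2$ by a proper fraction of $F$, up to a multiple of $(\tau^a)^2$.

We have $k_i-1=w_as_i^2/(w_i+w_a)$ and
\[
 w_a(w_i+w_a)D_i\ge w_iw_a(2w_a^2+w_i^2+w_iw_a)\ge3w_i^2s_a^2 .
\]
Hence $(k_i-1)D_i\ge3w_i^2\beta_i^2$.
Drop the index $i$ for a moment and suppose that $k>1$.
With $p=\xi-x$ and $E=3/(k-1)$, it follows that
\[
 F_i\ge p^2+2kx^2+E\bigl(p-(k-1)x\bigr)^2 .
\]
Inverting the matrix of this quadratic form in $(p,x)$, we get for every $\lambda\in\R$
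\[
 (x-\lambda\xi)^2\le\delta(k,\lambda)F_i,\qquad\delta(k,\lambda)=\frac{2k\lambda^2+(1-\lambda)^2+E(1-\lambda k)^2}{2k+E(k^2+1)} .
\]
If $k=1$, then $s_i=0$ and $\xi=x$, and the same holds with the limiting value $\delta(1,\lambda)=(1-\lambda)^2/2$.
We need only two values of $\lambda$:
\[
 \delta(k,\tfrac13)=\frac19\Bigl(1-\frac{14k-20}{5k^2-2k+3}\Bigr),\qquad
 \delta(k,\tfrac12)=\frac14\Bigl(1-\frac{11k-8}{5k^2-2k+3}\Bigr).
\]
For both of them,
\begin{equation}\label{eq:SmallLarge}
 \delta(k,\lambda)\le\frac{(1-\lambda)^2}{2}\ \ \text{if }1\le k\le2,\qquad
 \delta(k,\lambda)\le\lambda^2\Bigl(1-\frac4{5k}\Bigr)\ \ \text{if }k\ge2 .
\end{equation}
Put $\delta_i=\delta(k_i,\lambda)$ for $i\ne a$, and $\delta_a=(1-\lambda)^2/(1+w_a^2)$.
Then $\delta_a\le(1-\lambda)^2/2$, and $\delta_a\le\frac45\lambda^2$ if $w_a>2$.
By the Cauchy--Schwarz inequality,
\[
 (H^a-\lambda\tau^a)^2\le\theta F,\qquad\theta=\delta_1+\dots+\delta_n .
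\]

Call $i\ne a$ \emph{small} if $k_i\le2$, and call $a$ \emph{small} if $w_a\le2$.
The other indices are \emph{large}.
Let $\nu$ be the number of small indices.
If $\nu\le3$, take $\lambda=\frac13$ and get $\theta\le(n+\nu)/9$.
If $\nu\ge4$, take $\lambda=\frac12$ and get $\theta\le(2n-\nu)/8$.
Thus $\theta\le\frac89$ unless $n=6$ and $\nu\in\{3,4\}$, in which case these two bounds equal $1$.

In that remaining case we have $w_4\le2$, since $w_i\le k_i$. So $\Lambda=w_2$.
If $a$ is large, the bound for $\delta_a$ improves our estimate to $\theta\le1-\frac1{45}$.
If $a$ is small, then $k_i\le2w_i$ for all $i\neq a$.
There are at least two large indices, so one of them has $k_i\le2w_2$, and \eqref{eq:SmallLarge} gives $\theta\le1-\frac2{45w_2}$.

In every case, $\theta\le1-\eta$ with $\eta=1/(45\Lambda)$.
Therefore
\[
 (H^a)^2\le\Bigl(1+\frac\eta2\Bigr)\theta F+\Bigl(1+\frac2\eta\Bigr)\lambda^2(\tau^a)^2\le\Bigl(1-\frac\eta2\Bigr)F+\Bigl(1+\frac1{2\eta}\Bigr)(\tau^a)^2 .
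\]
So the block is at least $F/(90\Lambda)-23\Lambda(\tau^a)^2$.
Adding up all blocks proves the lemma.
\end{proof}

\begin{rem}
Let $n=7$, $a=7$, $s_1=s_2=s_3\to\infty$ and $s_4=\dots=s_7=0$.
Take $\xi_1=\xi_2=\xi_3=-4$ and $x_4=x_5=x_6=z=3$, and let all other components of $A$ vanish.
Then $\tau=0$ and $\mathcal Q\to120-144<0$.
\end{rem}

We turn to solutions of \eqref{eq:System}.
In the Hadamard manifold $\tilde N$, the Hessian of $\frac12\dist(\cdot,p)^2$ is at least the metric, and $\exp_p^{-1}$ is $1$-Lipschitz.
Since $Y_i$ is a non-negative multiple of $du(e_i)$ and $|Y_i|\le1$, this gives
\begin{equation}\label{eq:Mass}
 \langle Y,\nabla U\rangle\ge\sum_it_i-n\ell .
\end{equation}

\begin{lem}\label{Distance}
Let $T_*>0$. There is a constant $C=C(X,g,\ell,T_*)$ such that every smooth solution of \eqref{eq:System} with $T\ge T_*$ satisfies $\rho\le C(1+m^{-1/2})$.
In particular, $|\tau|^2\le4C^2m$ if $m\le1$.
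\end{lem}
\begin{proof}
Let $r=(1+\rho^2)^{1/2}$ and $p\ge0$.
We have $\nabla_i(\rho^2/2)=\langle du(e_i),U\rangle+b_i$ with $|b_i|\le\ell\rho$.
Moreover, $\langle Y_i,U\rangle\langle du(e_i),U\rangle\ge0$ for each $i$.
Together with \eqref{eq:Mass}, this shows
\[
 \langle Y,\nabla(r^pU)\rangle\ge r^p\Bigl(\sum_it_i-(p+1)n\ell\Bigr).
\]
Testing \eqref{eq:System} against $r^pU$, we obtain
\begin{equation}\label{eq:Test}
 \int_Xr^p\Bigl(\sum_it_i+m\rho^2\Bigr)\le(p+1)n\ell\int_Xr^p .
\end{equation}
Now $|\nabla r|\le s_1/T+\ell\le t_1+1/T_*+\ell$.
Hence $\int|\nabla r^q|\le Cq^2\int r^q$ for all $q\ge1$.
The Sobolev embedding $W^{1,1}\subset L^\kappa$ with $\kappa=n/(n-1)$ gives $\|r\|_{\kappa q}\le(Cq^2)^{1/q}\|r\|_q$.
Iteration over $q=1,\kappa,\kappa^2,\dots$ yields $\sup r\le C\|r\|_1$.
Finally, \eqref{eq:Test} for $p=0$ gives $\|\rho\|_2\le Cm^{-1/2}$.
\end{proof}

\begin{lem}\label{Maximum}
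Let $N$ be admissible and let $u$ be a smooth solution of \eqref{eq:System}.
At a maximum point of $W$, we have
\begin{equation}\label{eq:Maximum}
 \sum_{i\ne j}|K^N_{ij}|\,t_it_j+2m\sum_it_i\ \le\ -\scal_g+\sum_{i\ne j}\frac{K^X_{ij}}{w_i^2w_j^2}+2mn\ell+23\Lambda|\tau|^2 .
\end{equation}
Moreover, for a constant $C=C(X,g,N,\ell)$, one of the following holds at this point:
\begin{enumerate}
\item[(a)] $w_1\le1+CT(1+m+|\tau|^2)/m$;
\item[(b)] $n=6$ and $W\le C(1+T^2|\tau|^2)^3$.
\end{enumerate}
\end{lem}
\begin{proof}
At the maximum point, $\Delta_{g_u}\varphi\le0$.
So \eqref{eq:Maximum} follows from Lemmas~\ref{Bochner} and~\ref{Algebra} together with \eqref{eq:System} and \eqref{eq:Mass}.
If $\Lambda=1$, it implies $mt_1\le C(1+m+|\tau|^2)$ and hence (a).

Otherwise $n=6$, $w_4\le2$, $\Lambda=w_2$, and $\sec_N\le-\kappa_0$ for some $\kappa_0>0$.
The first sum in \eqref{eq:Maximum} is then at least $2\kappa_0T^{-2}(w_1-1)(w_2-1)$.
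If $2\kappa_0T^{-2}(w_1-1)\ge23|\tau|^2$, this sum absorbs $23(\Lambda-1)|\tau|^2$, and (a) follows as before.
If not, then $w_1\le1+12T^2|\tau|^2/\kappa_0$, and (b) follows from $W\le8w_1^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TechnicalTheorem}]
For $T\ge1$ and $0<m\le1$, let $u_T$ be a solution provided by Proposition~\ref{Existence}.
By Lemma~\ref{Distance}, it satisfies $|\tau|^2\le C_0m$, where $C_0$ is independent of $T$ and $m$.
With $C$ from Lemma~\ref{Maximum}, fix $m$ so small that
\begin{equation}\label{eq:ChoiceOfm}
 \sigma+(2n\ell+23C_0)m<\cN J^{2/n}\qquad\text{and}\qquad C(C_0m)^3<J .
\end{equation}
We claim that $\max W\le JT^n$ for all large $T$.
Since $|\Jac u_T|\le W/T^n$, this proves the theorem.

Suppose that $\max W>JT^n$ for a sequence $T\to\infty$, and evaluate everything at maximum points of $W$.
The second condition in \eqref{eq:ChoiceOfm} rules out alternative (b) for large $T$.
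So (a) holds, and $w_1\le C_mT$ for a constant $C_m$ independent of $T$.
Consequently,
\[
 w_n\ge W/w_1^{n-1}\ge JC_m^{1-n}\,T\longrightarrow\infty .
\]
Thus $\Lambda=1$ for large $T$, the sum involving $K^X_{ij}$ in \eqref{eq:Maximum} tends to zero, and $t_i=(1+o(1))\,w_i/T$ for all $i$.
By the definition of $\cN$, the left-hand side of \eqref{eq:Maximum} is at least
\[
 \cN\,(t_1\cdots t_n)^{2/n}\ge(1+o(1))\,\cN J^{2/n}.
\]
The right-hand side is at most $\sigma+(2n\ell+23C_0)m+o(1)$.
This contradicts \eqref{eq:ChoiceOfm}.
\end{proof}

\section{Volume and band width}\label{sec:Applications}

The Yamabe constant of a closed connected Riemannian $n$-manifold is
\[
 \mathcal Y(X,[g])=\inf_{v\ne0}\ \|v\|_{2n/(n-2)}^{-2}\int_X\Bigl(\frac{4(n-1)}{n-2}|\nabla v|^2+\scal_g\,v^2\Bigr).
\]
If it is non-negative, then the conformal class contains a metric with $\scal\ge0$.
If it is negative, then the class contains a metric of constant negative scalar curvature, and each such metric satisfies $\scal\cdot\vol^{2/n}=\mathcal Y(X,[g])$.
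See \cite{LP} for these facts.

We first prove a version of Theorem~\ref{MainTheorem} for targets which need not be Einstein.
For instance, it applies with $\cN(N)\ge n(n-1)$ whenever $\sec_N\le-1$.

\begin{thm}\label{GeneralTheorem}
Let $N$ be admissible and oriented with $\cN=\cN(N)>0$.
If a closed connected oriented $n$-manifold $X$ admits a map to $N$ of degree $d\ne0$, then every metric $g$ on $X$ satisfies
\[
 \mathcal Y(X,[g])\le-\cN\,\bigl(|d|\vol(N)\bigr)^{2/n}.
\]
\end{thm}
\begin{proof}
Every smooth map $u$ of degree $d$ satisfies $|d|\vol(N)\le\int_X|\Jac u|$.
By Theorem~\ref{TechnicalTheorem}, every metric on $X$ with $\scal\ge-\sigma$ and $\sigma\ge0$ therefore obeys
\begin{equation}\label{eq:Volume}
 \cN^{n/2}|d|\vol(N)\le\sigma^{n/2}\vol(X).
\end{equation}
The case $\sigma=0$ shows that $\mathcal Y(X,[g])<0$.
Now apply \eqref{eq:Volume} to a metric of constant scalar curvature in $[g]$.
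\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainTheorem}]
H\"older's inequality gives $\mathcal Y(X,[g])\ge-\|\scal_g^-\|_{n/2}$.
So the inequality follows from Theorem~\ref{GeneralTheorem} and \eqref{eq:Einstein}.

Suppose that $\scal_g\ge-\cN$ and $\vol(X,g)=|d|\vol(N)$.
Let $g_t$ be the Ricci flow starting at $g$, and put $\sigma(t)=\cN/(1+2\cN t/n)$.
The evolution equation $(\partial_t-\Delta)\scal=2|\Ric|^2\ge\frac2n\scal^2$ and the maximum principle give $\scal_{g_t}\ge-\sigma(t)$.
As $\frac{d}{dt}\vol(X,g_t)=-\int\scal_{g_t}$, the function $\sigma(t)^{n/2}\vol(X,g_t)$ is non-increasing.
If $g$ is not Einstein, the strong maximum principle gives $\min\scal_{g_t}>-\sigma(t)$ for small $t>0$.
This contradicts \eqref{eq:Volume}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorYamabe}]
The Einstein metric has Yamabe constant $\scal_N\cdot\vol(N)^{2/n}$.
The first two assertions thus follow from Theorem~\ref{GeneralTheorem}, applied to the identity of $N$ and to the given map.
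Collapsing $Z$ defines a map $N\#Z\to N$ of degree one, so $\mathcal Y(N\#Z)\le\mathcal Y(N)$.
The converse is Kobayashi's inequality \cite{Kob}, which states that $\mathcal Y(M_1\#M_2)\ge\mathcal Y(M_1)$ if $\mathcal Y(M_1)\le0\le\mathcal Y(M_2)$.
\end{proof}

For bands we combine Theorem~\ref{GeneralTheorem} with Gromov's $\mu$-bubbles \cite{GroFL}.
The idea of bounding the volume of a stable hypersurface by its Yamabe invariant is taken from \cite{CG,Mor}.

\begin{proof}[Proof of Theorem~\ref{BandTheorem}]
Let $0<l'<l$.
Smoothing the signed distance to $\Sigma_0$, we find a smooth function $x\colon V\to\R$ with $|dx|\le1$, $\pm x\ge0$ on $V_\pm$, and $|x|>l'$ on $\partial V$.
After a small increase of $l'$, we may assume that $\pm l'$ are regular values.
On $\{|x|<l'\}$, put
\[
 h=-\frac{n\pi}{(n+1)l'}\tan\frac{\pi x}{2l'},\qquad\text{so that}\qquad\frac{n+1}{n}h^2-2|dh|\ge-\frac{n\pi^2}{(n+1)l'^2}.
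\]
Among sets $\Omega$ which differ from $V_-$ only in a compact subset of $\{|x|<l'\}$, minimise
\[
 \mathcal A(\Omega)=\vol\bigl(\partial\Omega\cap\operatorname{int}V\bigr)-\int(\chi_\Omega-\chi_{V_-})\,h .
\]
Since $\dim V\le7$, a minimiser exists, and $\Sigma=\partial\Omega\cap\operatorname{int}V$ is a smooth closed hypersurface homologous to $\Sigma_0$.
The second variation formula gives
\[
 \int_\Sigma\bigl(2|\nabla v|^2+\scal_\Sigma v^2\bigr)\ge\int_\Sigma\Bigl(\scal_V+\frac{n+1}{n}h^2-2|dh|\Bigr)v^2
\]
for every smooth function $v$.
See \cite[Section~5]{GroFL} and \cite{Zhu} for these statements.
The right-hand side is at least $-\sigma'\int v^2$, where $\sigma'=\frac{n\pi^2}{(n+1)l'^2}-\sigma$.
Our choice of signs ensures $(\chi_\Omega-\chi_{V_-})h\le0$, and hence
\[
 \vol(\Sigma)\le\mathcal A(\Omega)\le\mathcal A(V_-)=\vol(\Sigma_0).
\]

Let $\Sigma_j$ be the components of $\Sigma$ and $d_j$ the degrees of their maps to $N$. Then $\sum d_j=d$.
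Since $4(n-1)/(n-2)\ge2$, H\"older's inequality shows that the Yamabe constant of $\Sigma_j$ is at least $-\max(\sigma',0)\vol(\Sigma_j)^{2/n}$.
By Theorem~\ref{GeneralTheorem}, we conclude that $\sigma'>0$ and
\[
 \sigma'^{\,n/2}\vol(\Sigma_j)\ge|\scal_N|^{n/2}|d_j|\vol(N)
\]
for all $j$.
Sum over $j$ and let $l'\to l$.
\end{proof}

\appendix
\section{Existence of solutions}\label{AppendixExistence}

Here we prove Proposition~\ref{Existence} by the continuity method.
The passage from a gradient bound to a Hessian bound rests on a Liouville theorem, in the spirit of Hildebrandt, Jost and Widman \cite{HJW}.
We use two classical facts, for $n\ge3$.

\begin{enumerate}
\item[(i)] \cite{LSW} For a uniformly elliptic symmetric scalar operator in divergence form with bounded coefficients, the Dirichlet Green function of $B_R\subset\R^n$ satisfies $G(0,y)\ge c|y|^{2-n}$ on $B_{R/2}$. The constant $c>0$ depends only on $n$ and the ellipticity bounds.
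\item[(ii)] \cite{GM}, \cite[Chapter~IV]{Gia} Consider a system $\dv(a(\zeta)\nabla\zeta)=0$ with bounded, uniformly continuous and uniformly positive definite coefficients $a$. Let $\Phi(R)$ be the mean square oscillation of a solution $\zeta$ on $B_R$. There are $\epsilon_0>0$ and $\vartheta\in(0,1)$, depending only on the system, such that $\Phi(R)\le\epsilon_0$ implies $\Phi(\vartheta R)\le\frac12\Phi(R)$.
\end{enumerate}

The computation leading to \eqref{eq:DY} shows that the Hessian of $L$ is positive definite, because $\alpha_{jk}>\beta_{jk}\geq0$.
So \eqref{eq:System} is uniformly elliptic wherever $du$ is bounded.

\begin{lem}\label{Liouville}
Let $3\le n\le6$ and $T>0$. Every smooth solution $u\colon\R^n\to\R^n$ of $\dv Y=0$ with bounded gradient is affine.
\end{lem}
\begin{proof}
Lemmas~\ref{Bochner} and~\ref{Algebra} are local statements, and they give $\Delta_{g_u}\varphi\ge c|\nabla^2u|^2$ for some $c>0$.
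The function $\varphi$ is bounded, and $W\Delta_{g_u}$ is a uniformly elliptic operator in divergence form.
Compare the non-negative supersolution $\sup\varphi-\varphi$ with the Green potential on $B_R$ and let $R\to\infty$.
By (i), we obtain
\[
 \int_{\R^n}|y|^{2-n}|\nabla^2u|^2\,dy<\infty .
\]
Dominated convergence now gives $R^{2-n}\int_{B_R}|\nabla^2u|^2\to0$ as $R\to\infty$.
By the Poincar\'e inequality, the mean square oscillation $\Phi(R)$ of $\zeta=du$ tends to zero.
Differentiating the equation shows that $\zeta$ solves a system as in (ii); the coefficients only matter on a bounded set of values.
For fixed $R$ and large $j$, we get $\Phi(R)\le2^{-j}\Phi(\vartheta^{-j}R)$.
Hence $\Phi(R)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Existence}]
Fix $T_0,m_0>0$ and put $\mu=m_0/T_0$.
For $T\in[0,T_0]$, consider
\begin{equation}\label{eq:Family}
 \dv\bigl(du\,(1+T^2du^*du)^{-1/2}\bigr)=\mu U .
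\end{equation}
For $T>0$ this is \eqref{eq:System} with $m=\mu T$.
For $T=0$ it is solved by the harmonic map $u=f$.

Equation \eqref{eq:Family} is the Euler--Lagrange equation of $\int_X\bigl(L_T(du)+\frac\mu2\rho^2\bigr)$, where $L_T(\xi)=T^{-2}(L(T\xi)-n)$ and $L_0(\xi)=\frac12|\xi|^2$.
The second variation in the direction of a section $v$ of $u^*TN$ is at least
\[
 \int_X\Bigl(D^2L_T(\nabla v,\nabla v)-\sum_i\frac1{w_i}\bigl\langle R^N(v,du(e_i))du(e_i),v\bigr\rangle+\mu|v|^2\Bigr)\ \ge\ \mu\int_X|v|^2 .
\]
So the linearisation at a solution is a definite, self-adjoint, strongly elliptic operator.
It is therefore an isomorphism $C^{2,\alpha}\to C^{0,\alpha}$.
By the implicit function theorem and Schauder theory, the set of $T$ for which \eqref{eq:Family} has a smooth solution is open in $[0,T_0]$.
In particular, it contains $[0,T_*]$ for some $T_*>0$.

It remains to bound solutions uniformly for $T\in[T_*,T_0]$.
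Lemma~\ref{Distance} bounds $\rho$ and $\tau$.
Either alternative in Lemma~\ref{Maximum} then bounds $\max W$, and hence $|du|$.

Suppose that $\max|\nabla du_j|=1/r_j\to\infty$ along a sequence of solutions, with the maxima attained at points $x_j$.
Multiply the metrics of both $X$ and $N$ by $r_j^{-2}$, and use normal coordinates centred at $x_j$ and $u_j(x_j)$.
The first derivatives remain bounded, and $|\nabla du_j|\le1$ with equality at the origin.
The right-hand sides of the rescaled equations tend to zero in $C^1$.
By the Schauder estimates, a subsequence converges in $C^2_{\mathrm{loc}}$ to a solution $u\colon\R^n\to\R^n$ of $\dv Y=0$ for some $T\in[T_*,T_0]$.
This limit is smooth, has bounded gradient and satisfies $|\nabla^2u(0)|=1$, contradicting Lemma~\ref{Liouville}.

Thus $|\nabla du|$ is uniformly bounded, and the Schauder estimates bound all higher derivatives.
So the set of solvable parameters is also closed, and it contains $T_0$.
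\end{proof}

\end{document}
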